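# The Eisenstein cohomology of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the cohomology of the congruence subgroups of $\mathrm{GL}_n$ over a number field in terms of cuspidal representations. The computation covers every degree, every algebraic coefficient system and the Hecke action. Each cuspidal support contributes the cohomology of an explicit complex built from Speh representations and invariant differential forms. A parity rule deletes certain differentials when a central Rankin–Selberg $L$-value vanishes. As applications we obtain the Betti numbers of $\mathrm{SL}_n(\mathbb Z)$ in all degrees for $n\le17$, and in degrees $\ge\binom{n-1}2-5$ for all $n$. We also answer a question of Brown, Chan, Galatius and Payne on the cohomology of $\mathcal A_g$.

## 1. Results

### 1.1. The problem and previous work

Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and let $G=\mathrm{GL}_n$. Let $\mathfrak g$ be the complexified Lie algebra of $G(F_\infty)$ and $K$ the standard maximal compact subgroup. Let $V$ be the irreducible algebraic representation of highest weight $(\lambda^\tau)_{\tau:F\to\mathbb C}$, twisted by $\varepsilon\circ\det$ for a character $\varepsilon$ of $\pi_0(F_\infty^\times)$. Put
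$$H_c^*(V)=\varinjlim_U H_c^*\big(G(F)\backslash G(\mathbb A)/KU,\;V\big).$$
We do not divide by the centre. By Poincaré duality, these $G(\mathbb A_f)$-modules determine the cohomology of all congruence subgroups. A central aim of Harder's theory of Eisenstein cohomology is to express them in terms of cusp forms.

Franke [Fr1] constructed a spectral sequence from the discrete spectra of Levi subgroups to the cohomology. It determines the alternating sum of the cohomology groups, which Weselmann [We] writes as a sum over partitions and compares with the cohomology of Siegel modular varieties. The individual groups depend on the differentials. The main known results are these.

* Harder treated $n=2$ [Ha]. For $n=3$ over $\mathbb Q$ see [LS, BHHM], and for $\mathrm{GL}_4(\mathbb Z)$ see the partial results in [Ho2].
* The spectral sequence degenerates for regular highest weights [Fr1]. Supports in maximal parabolic subgroups are studied in [FS, HR].
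* Franke [Fr2] computed the summand containing the constant functions, by a complex of compact duals. Our complex generalizes his.
* The rational cohomology of $\mathrm{SL}_n(\mathbb Z)$ has been computed from Voronoi complexes for $n\le7$ [EGS]. For $n\le11$ only Franke's summand occurs; compare [GG].
* Deng [De] recently proved the Church–Farb–Putman conjecture, that $H^k(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=0$ for $k>\binom{n-1}2$. Lower bounds at and below this degree are proved in [AMP, BCGP, BPP, PW].

We treat all $n$, $F$ and $V$, all levels, and all cuspidal supports.

### 1.2. The complex

**Supports.** Put $\Lambda^\tau=\{\lambda^\tau_k+\frac{n+1}2-k:1\le k\le n\}$. A *support* is a set $\sigma=\{\sigma_1,\dots,\sigma_r\}$ of cuspidal automorphic representations of groups $\mathrm{GL}_{m_i}(\mathbb A)$ whose infinitesimal characters $-\Lambda_i^\tau$ satisfy $\Lambda^\tau=\bigsqcup_i\Lambda_i^\tau$ for all $\tau$.

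Write $\sigma_i=\pi_i|\cdot|^{s_i}$ with $\pi_i$ unitary and $s_1\le\dots\le s_r$. By purity [Cl, Lemme 4.9], $\pi_{i,\infty}$ is tempered and $s_i\in\frac12\mathbb Z$. Set
$$\ell_{ij}=\sum_\tau\#\{(a,b)\in\Lambda_i^\tau\times\Lambda_j^\tau:a<b\},\qquad 
q_\sigma=\sum_i\Big(r_1\Big\lfloor \frac{m_i^2}4\Big\rfloor+r_2\binom{m_i}2\Big)+\sum_{i<j}\ell_{ij}.$$

**Chains and blocks.** Join the vertices $i$ and $j$ by an *edge* if $\sigma_j\cong\sigma_i|\cdot|$. Let $\mathcal E$ be the set of edges. The components of this graph are paths, called *chains*. For $E\subset\mathcal E$, the components of the graph with edge set $E$ are the *blocks* of $E$.

A block $S$ has an underlying unitary representation $\pi_S$ and a *centre* $s_S$, the mean of its $s_i$. Let $\Sigma_S$ be the Mœglin–Waldspurger representation $\mathrm{Speh}(\pi_S,|S|)|\cdot|^{s_S}$. It is the image of the normalized intertwining operator from the product of the $\sigma_i$, $i\in S$, in decreasing order to their product in increasing order [MW1]. Products always denote normalized parabolic induction.

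Order the chains by increasing centre, breaking ties arbitrarily. Order the blocks of $E$ by increasing centre, breaking ties by the order of their chains. In this order put
$$\Pi_E=\mathop{\times}_S\Sigma_{S,f}.$$
Removing $e\in E$ cuts one block $S$ into a lower part $S_1$ and an upper part $S_2$. Define
$$N_{E,e}:\Pi_E\to\Pi_{E-e}$$
by embedding $\Sigma_S$ in $\Sigma_{S_1}\times\Sigma_{S_2}$ and applying the normalized intertwining operator that restores the order. We show in §2 that this operator has no pole.

**Forms.** For a chain $C$ of representations of $\mathrm{GL}_m$, define the real algebra
$$T_C=\prod_{v\text{ real}}\big(\mathbb C^{\lfloor m/2\rfloor}\times\mathbb R^{m\bmod 2}\big)\times\prod_{v\text{ complex}}\mathbb C^m .$$
If $m$ is odd, attach to the factor $\mathbb R$ at $v$ the sign
$$\eta_{C,v}=\varepsilon_v(-1)\,\omega_{\pi_{i,v}}(-1)\,(-1)^{a_i-s_i-(n-m)/2}. \tag{1}$$
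Here $i$ is any vertex of $C$, $\omega$ denotes the central character, and $a_i$ counts the $j$ with $m_j$ odd and $s_j<s_i$.

Let $X$ be the tautological matrix of one-forms on the space of $d\times d$ Hermitian matrices over $T_C$. Each field factor $\kappa$ of $T_C$ gives forms $\omega_{\kappa,j}=\operatorname{tr}(X_\kappa^{2j-1})$ of degree $2j-1$. These vanish exactly when $j>d$, or when $\kappa=\mathbb R$ and $j$ is even. A real factor also gives the Pfaffian $\operatorname{Pf}(X_\kappa^2)$ of degree $d$, taken to be $0$ for odd $d$. Put
$$\Omega_C(d)=\textstyle\bigwedge\big\langle\,\omega_{\kappa,1}-\omega_{\kappa',1},\ \ \omega_{\kappa,j}\ (j\ge2)\,\big\rangle\cdot\prod_{\kappa\text{ real of sign }-1}\operatorname{Pf}(X_\kappa^2).$$

List the blocks of $E$ chain by chain, in increasing order within each chain, and put $\Omega_E=\bigotimes_C\bigotimes_{S\subset C}\Omega_C(|S|)$. Restriction to block-diagonal matrices gives $\operatorname{res}:\Omega_E\to\Omega_{E-e}$. It sends $\omega$ to $\omega\otimes1+1\otimes\omega$ and $\operatorname{Pf}$ to $\operatorname{Pf}\otimes\operatorname{Pf}$. Let $k(E,e)$ be the position in this list of the block containing $e$.

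**The parity rule.** Let $h(S,S')$ be the number of pairs $(i,j)\in S\times S'$ with $|s_i-s_j|=\frac12$. Suppose that $e\in E$ cuts $S$ into $S_1$ and $S_2$. Call $e$ *obstructed in $E$* if some other block $S'$ of $E$ satisfies
$$L(\tfrac12,\pi_S\times\tilde\pi_{S'})=0,\qquad h(S_1,S')\text{ and }h(S_2,S')\text{ both odd}.$$
In that case $S'$ contains a vertex whose exponent is the midpoint of the exponents of the two ends of $e$.

Let $b(E)$ be the number of blocks. Define
$$\mathcal K_\sigma=\bigoplus_{E\subset\mathcal E}\Omega_E\otimes\Pi_E,\qquad 
d=\sum_{e\in E\text{ unobstructed}}(-1)^{k(E,e)}\operatorname{res}\otimes N_{E,e},$$
where a form of degree $j$ in $\Omega_E$ is placed in degree $j+b(E)$.

> **Theorem A.** Each $\mathcal K_\sigma$ is a complex, and for every $k$ there is an isomorphism of $G(\mathbb A_f)$-modules
> $$H_c^k(V)\cong\bigoplus_\sigma H^{k-q_\sigma}(\mathcal K_\sigma).$$

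The cuspidal spectrum and the vanishing of central values are the inputs to this formula. Orders of vanishing play no role. We make no assertion about cup products or rational structures.

*Example.* Take $F=\mathbb Q$, $n=4$, $V=\operatorname{sgn}\circ\det$ and $\sigma=\{|\cdot|^{-1/2},\pi,|\cdot|^{1/2}\}$, where $\pi$ comes from a newform of weight four. The shifted complex is
$$1_{\mathrm{GL}_2}\times\pi_f\longrightarrow|\cdot|^{-1/2}\times\pi_f\times|\cdot|^{1/2}$$
in degrees $5$ and $6$. The arrow is zero if $L(\frac12,\pi)=0$. Ash, Gunnells and McConnell [AGM] observed such classes in degree five numerically.

### 1.3. Level one

Let $F=\mathbb Q$ and $Y_n=\mathrm{GL}_n(\mathbb Z)\backslash \mathrm{GL}_n(\mathbb R)/\mathrm O(n)$. Write $\eta_C=\pm$ for the sign (1), with $\eta_C=+$ for even $m$. Let $e_j=\lceil m/2\rceil$ for odd $j$ and $e_j=\lfloor m/2\rfloor$ for even $j$. Put $z_+=t$, $z_-=q^2t^2$, and
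$$\phi_{m,d}=\frac1{1+q}\prod_{j=1}^d(1+q^{2j-1})^{e_j},\qquad 
\mathsf A_m^+=1+\sum_{d\ge1}\phi_{m,d}\,z_+^d,\qquad 
\mathsf A_m^-=1+\sum_{d\ge1}\phi_{m,2d}\,z_-^{d},$$
$$\mathsf P_m^\pm=\frac{1+qz_\pm}{1+q-q(1-z_\pm)\mathsf A^\pm_m}.$$

> **Theorem B.** The groups $H_c^*(Y_n,V)$ are given by Theorem A with $\sigma$ unramified at all primes, each $\Pi_E$ replaced by $\mathbb C$, and each $N_{E,e}$ replaced by $1$. If no edge is ever obstructed, the contribution of $\sigma$ has Poincaré polynomial
> $$q^{q_\sigma}\prod_C\,[t^{|C|}]\,\mathsf P_{m_C}^{\eta_C}(t,q).$$

For $m=1$, with $\chi_k=\prod_{j=1}^{k-1}(1+q^{4j+1})$, the two series are
$$\mathsf P_1^+=\frac{1+qt}{1-\sum_{k\ge1}\chi_k\,q^{4k+2}t^{2k+1}},\qquad 
\mathsf P_1^-=\frac{1+q^3t^2}{1-\sum_{k\ge1}\chi_k\,q^{6k+4}t^{2k+2}}. \tag{2}$$
Let $c_g$ be the number of ordered decompositions of $g$ into odd parts $\ge3$. Let $\mathcal A_g$ be the moduli space of principally polarized abelian varieties.

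> **Theorem C.**
> 1. For $k\ge\binom{n-1}2-5$, the dimension of $H^k(\mathrm{SL}_n(\mathbb Z);\mathbb Q)$ is the coefficient of $t^nq^{\binom{n+1}2-k}$ in $\mathsf P_1^++\mathsf P_1^-$. In particular, for $n\ge3$,
> $$\dim H^{\binom{n-1}2}(\mathrm{SL}_n(\mathbb Z);\mathbb Q)=c_{n-1}.$$
> 2. For all $g$ we have $\dim W_0H_c^{2g}(\mathcal A_g)=c_g$, and $W_0H_c^{2g+j}(\mathcal A_g)=0$ for $1\le j\le4$.

Part 1 contains Deng's theorem, which we do not use. Brown, Chan, Galatius and Payne asked whether $\bigoplus_gW_0H_c^{2g}(\mathcal A_g;\mathbb R)$ is the tensor algebra on the classes $\omega^5,\omega^9,\dots$ [BCGP, Question 1.17]. That algebra injects by [BPP], and it has dimension $c_g$ in genus $g$. So part 2 answers the question affirmatively.

**Method.** We describe the dual of the space of automorphic forms by residue conditions inside a single induced representation (§§2–3). Cohomological induction transfers these conditions to a principal series of a smaller group (§4). There an iterated residue gives a quasi-isomorphism onto $\mathcal K_\sigma$ (§5).

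## 2. Intertwining operators

Fix $\sigma$. Let $R=\mathbb C[[x_1,\dots,x_r]]$, with maximal ideal $\mathfrak m$. For an edge $e=(i,j)$ put $x_e=x_j-x_i$. Put
$$R_E=R/(x_e:e\in E),\qquad y_E=\prod_{e\notin E}x_e .$$
The ring $R_E$ has one variable $x_S$ for each block. We write $f|_E$ for reduction to $R_E$.

For an order $w$ of the vertices, let $I_w$ be the product of the $\sigma_i|\cdot|^{x_i}$ in that order. As an $R$-module it is the space of finite vectors in the compact model, tensored with $R$. Finiteness statements always refer to a fixed $K$-type and a fixed level.

Let $E(w)$ be the set of edges whose upper end precedes the lower end in $w$. Listing the blocks of $E$ by increasing centre gives two special orders:

* $u_E$, in which each block is increasing;
* $w_E$, in which each block is decreasing.

Thus $E(w_E)=E$. Put $u=u_\emptyset$ and $I=I_u=I_\infty\otimes_RI_f$. Also put
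$$J_E=\mathop{\times}_S\Sigma_S|\cdot|^{x_S}\ \subset\ I_{u_E}\otimes_R R_E .$$
This is a direct summand as an $R_E$-module.

We use the following standard facts [MW1, Sh]. The global intertwining operators $M_{w\to w'}$ and their normalized versions $N_{w\to w'}$ are meromorphic and transitive. For the exchange of adjacent vertices $i,j$, with $i$ first, they depend only on $z=s_i-s_j+x_i-x_j$, and
$$M=\gamma_{ij}(z)N,\qquad \gamma_{ij}(z)=\frac{L(z,\pi_i\times\tilde\pi_j)}{\epsilon(z,\pi_i\times\tilde\pi_j)\,L(z+1,\pi_i\times\tilde\pi_j)} .$$
Each local factor of this $N$ is holomorphic and nonzero for $\operatorname{Re}z\ge0$. The completed $L$-function satisfies a functional equation and has no zeros on $\operatorname{Re}z\ge1$. Its only real poles are simple poles at $0$ and $1$, present when $\pi_i\cong\pi_j$.

Let $\nu_{ij}=\nu_{ji}$ be its order of vanishing at $\frac12$. There are two cases.

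* If $\pi_i\not\cong\pi_j$, then $\gamma_{ij}$ has order $\pm\nu_{ij}$ at $\pm\frac12$, and order $0$ elsewhere on $\frac12\mathbb Z$.
* If $\pi_i\cong\pi_j$, then $s_i-s_j$ is a nonzero integer. Here $\gamma_{ij}$ has a simple pole at $1$, and order $0$ at the integers $\ge2$.

Sorting $w$ into $u$ only exchanges pairs with $s_i\ge s_j$. Hence $N_{w\to u}$ is holomorphic at $0$, and
$$y_\emptyset M_{w\to u}=(\text{unit of }R)\cdot y_{E(w)}\,\mu_w\,N_{w\to u},\qquad 
\mu_w=\prod_{\substack{s_i=s_j+1/2\\ i\text{ before }j\text{ in }w}}(x_i-x_j)^{\nu_{ij}}. \tag{3}$$

Two chains *overlap* if the real intervals spanned by their exponents meet.

**Lemma 1.** *If $i$ and $j$ lie in distinct overlapping chains, then $\ell_{ij}=\ell_{ji}$, and the archimedean normalized operator exchanging $i$ and $j$ is invertible over $R$.*

*Proof.* At an infinite place, let $\zeta^a\bar\zeta^{\,b}$ and $\zeta^{a'}\bar\zeta^{\,b'}$ be characters of $\mathbb C^\times$ in the Langlands parameters of $\sigma_i$ and $\sigma_j$. Let $i$ and $j$ move along their chains. The integers $a-a'$ and $b-b'$ change in steps of one. They never vanish, because the sets $\Lambda^\tau_k$ are disjoint. So their signs are constant.

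Their sum is $2(s_i-s_j)$, which takes a value $\ge0$ and a value $\le0$. Therefore the two signs are opposite. This gives $\ell_{ij}=\ell_{ji}$.

It also shows that $L(1,\tilde\sigma_{i,v}\times\sigma_{j,v})$ is finite, since its factors are $\Gamma_{\mathbb C}(1+\max(a'-a,b'-b))$. For $s_i\ge s_j$, this is the criterion for $\sigma_{i,v}\times\sigma_{j,v}$ to be irreducible ([CS, Prop. 5.3]; compare [HR]). The normalized operator is holomorphic and nonzero there, so it is invertible. ∎

Let $o$ be the order that lists the vertices chain by chain, each chain increasing. Any two of the orders $o$ and $u_E$ differ only on pairs of vertices in distinct overlapping chains. By Lemma 1, the archimedean operators between these orders are isomorphisms.

**Lemma 2.**

(a) *Let $S,S'$ be disjoint subpaths of chains with $s_S\ge s_{S'}$. The normalized operator exchanging $\Sigma_S|\cdot|^{x_S}$ and $\Sigma_{S'}|\cdot|^{x_{S'}}$, with $S$ first, is holomorphic at $0$.*

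(b) *If $E\subset E(w)$, then $N_{w\to u_E}$ restricts to a holomorphic map $I_w\otimes R_E\to J_E$. It is surjective for $w=w_E$.*

*Proof.* All the restrictions make sense as meromorphic operators. Indeed, within a block we only make exchanges with $s_i>s_j$, and every other exchange is a meromorphic function of some $x_S-x_{S'}$.

(a) First suppose $s_S=s_{S'}$. Then $\pi_S\not\cong\pi_{S'}$. The constant term identifies the restriction of $M$ with the global intertwining operator for two discrete representations on the unitary axis. That operator is holomorphic [MW2, IV.3.11]. The multiset of differences $s_i-s_j$ for $(i,j)\in S\times S'$ is symmetric about $0$. So $\prod\gamma_{ij}$ is a unit, and $N$ is holomorphic.

Now suppose $s_S>s_{S'}$, and induct on $|S|+|S'|$. The case of two single vertices was recalled above. If $|S'|\ge2$, embed $\Sigma_{S'}$ in $\sigma_{\min S'}\times\Sigma_{S'-\min S'}$. Both factors have centre at most $s_{S'}+\frac12\le s_S$, so induction applies to each. If $|S'|=1$ and $|S|\ge2$, use $\Sigma_S\subset\Sigma_{S-\max S}\times\sigma_{\max S}$ in the same way.

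(b) Induct on the number of vertices. The first vertex $k$ of $w$ is the top of its block $S$. Apply the induction hypothesis to the other vertices, with $S$ replaced by $S^-=S-k$. If $S^-$ is empty, move $\sigma_k$ to its place using (a).

Otherwise use (a) to put $S^-$ last among the blocks of its centre, and then to move $\sigma_k$ past the blocks preceding $S^-$. The exchange of $\sigma_k$ with $\Sigma_{S^-}$ has image $\Sigma_S$. We have $s_S=s_{S^-}+\frac12$, and all centres lie in $\frac12\mathbb Z$. So the centres are now weakly increasing, and (a) lets us reorder any ties.

Surjectivity for $w_E$ is the definition of the $\Sigma_S$. ∎

Write $\nu_{SS'}$ for $\nu_{ij}$ with $i\in S$ and $j\in S'$. Put
$$\mu_E=\prod(x_S-x_{S'})^{\nu_{SS'}\lfloor h(S,S')/2\rfloor}\in R_E,$$
where the product is over pairs of blocks such that the chain of $S$ precedes that of $S'$.

**Lemma 3.** *If $E\subset E(w)$, then $\mu_E$ divides $\mu_w|_E$. Moreover $\mu_{w_E}|_E=\pm\mu_E$. For $e\in E$, the quotient $\mu_E/(\mu_{E-e}|_E)$ lies in $R_E$. Its constant term is $0$ if $e$ is obstructed in $E$, and $1$ otherwise.*

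*Proof.* The $h$ pairs counted by $h(S,S')$ form a path that rises in steps of $\frac12$ and alternates between $S$ and $S'$. Two consecutive steps span an edge of $E$, so $w$ inverts at least one of them. Thus $w$ inverts at least $\lfloor h/2\rfloor$ steps.

The order $w_E$ inverts every other step. If $h$ is odd, the path starts in the block of smaller centre, so the first step is not inverted. Hence $w_E$ inverts exactly $\lfloor h/2\rfloor$ steps.

Finally, $h(S,S')=h_1+h_2$ with $h_k=h(S_k,S')$. The number $\lfloor (h_1+h_2)/2\rfloor-\lfloor h_1/2\rfloor-\lfloor h_2/2\rfloor$ is $1$ if both $h_k$ are odd, and $0$ otherwise. ∎

Define
$$A_E=N_{u_E\to u,\infty}(J_{E,\infty})\subset I_\infty\otimes R_E,\qquad 
Q_E=\mu_E\,N_{u_E\to u,f}(J_{E,f})\subset I_f\otimes R_E .$$
By Lemma 1, $A_E$ is an $R_E$-direct summand. The operator $N_{u_E\to u,f}$ only exchanges vertices of different chains. So it is generically invertible even after all the $x_e$ are set to zero. This gives the first two of the following properties.

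**(Q1)** The map $\mu_EN_{u_E\to u,f}:J_{E,f}\to Q_E$ is an isomorphism. Thus $Q_E$ is free over $R_E$, and $Q_E/\mathfrak mQ_E=\Pi_E$.

**(Q2)** For $e\notin E$, the map $Q_E/x_eQ_E\to I_f\otimes R_{E+e}$ is injective.

**(Q3)** For $e\in E$ we have $Q_E\subset Q_{E-e}/x_eQ_{E-e}$. The induced map $\Pi_E\to\Pi_{E-e}$ is $0$ if $e$ is obstructed in $E$, and $N_{E,e}$ otherwise.

To prove (Q3), note that passing from $u_E$ to $u_{E-e}$ moves $S_1$ to the left and $S_2$ to the right by exchanges of the kind in Lemma 2(a). The archimedean factor of this operator is invertible, so its finite factor is holomorphic on $J_{E,f}$. The value of the finite factor at $0$ is $N_{E,e}$ by definition. Now use transitivity and Lemma 3.

## 3. Automorphic forms and residue conditions

Put
$$\mathcal L=\sum_w y_\emptyset M_{w\to u}(I_w)\ \subset\ I .$$
This module depends on $\sigma$.

**Proposition 4.** $H_c^k(V)\cong\bigoplus_\sigma H^k(\mathfrak g,K;\mathcal L\otimes V)$.

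*Proof.* Let $\mathscr A$ be the space of automorphic forms with the generalized infinitesimal character of $V$. Let $\mathrm{or}$ be the orientation character. We use two theorems of Franke and Franke–Schwermer [Fr1, Thms. 14 and 18; FS, Thm. 1.4].

* The ordinary cohomology with coefficients in $V^\vee\otimes\mathrm{or}$ is $H^*(\mathfrak g,K;\mathscr A\otimes V^\vee\otimes\mathrm{or})$.
* We have $\mathscr A=\bigoplus_\sigma\mathscr A_\sigma$, where $\mathscr A_\sigma$ is spanned by the Taylor coefficients at $0$ of the functions $p(x)\mathrm{Eis}(\varphi,x)$. Here $\varphi$ lies in the contragredient family $\tilde I=\mathop{\times}\tilde\sigma_i|\cdot|^{-x_i}$, and $p$ is any nonzero polynomial clearing the poles near $0$.

These results are usually stated modulo the central subgroup $\mathbb R_{>0}$. Our version follows by tensoring with polynomials in $\log|\det|$.

The cuspidal constant terms of $\mathrm{Eis}(\varphi,x)$ are given by the adjoints $\tilde M_w:\tilde I\to\tilde I_w$ of the operators $M_{w\to u}$ [MW2, II.1.7–8]. They control its poles [MW2, IV.1.9]. By (3) we may therefore take $p=y_\emptyset$.

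Let $\mathcal D$ be the continuous dual of $R$, that is, the space of derivatives at $0$. Taking Taylor coefficients gives an equivariant surjection $\tilde I\otimes_R\mathcal D\to\mathscr A_\sigma$. An automorphic form vanishes exactly when its cuspidal constant terms vanish. Since the $\sigma_i$ are distinct, the terms belonging to different $w$ are linearly independent. So $\mathscr A_\sigma$ is isomorphic to the image of
$$(y_\emptyset\tilde M_w)_w:\ \tilde I\otimes_R\mathcal D\longrightarrow\bigoplus_w\tilde I_w\otimes_R\mathcal D .$$

This map is the continuous dual of the map $\bigoplus_wI_w\to I$ whose image is $\mathcal L$. Continuous duality is exact on finitely generated $R$-modules. Hence $\mathscr A_\sigma$ is the continuous contragredient of $\mathcal L$. Now apply Poincaré duality for relative Lie algebra cohomology [BW, Ch. I] and for the locally symmetric spaces. ∎

Enumerate the subsets of $\mathcal E$ as $E_1,E_2,\dots$ by weakly decreasing size. Let $\mathcal L_k$ consist of the $f\in\mathcal L$ with $f|_{E_j}=0$ for all $j<k$.

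**Proposition 5.** *We have*
$$\mathcal L=\{f\in I:\ f|_E\in A_E\otimes_{R_E} Q_E\text{ for all }E\}.$$
*For $E=E_k$, restriction gives an isomorphism $\mathcal L_k/\mathcal L_{k+1}\cong A_E\otimes y_EQ_E$.*

*Proof.* Call the right-hand side $\mathcal L'$, and filter it in the same way. By (3), the image of $I_w$ restricts to zero on $E$ unless $E\subset E(w)$. If $E\subset E(w)$, it restricts into $A_E\otimes Q_E$ by Lemmas 2(b) and 3. So $\mathcal L\subset\mathcal L'$.

Let $E=E_k$ and $f\in\mathcal L'_k$. Then $f|_{E+e}=0$ for each $e\notin E$. By (Q2), $f|_E$ is divisible by each such $x_e$ in the free module $A_E\otimes Q_E$. So it is divisible by $y_E$, and $\mathcal L'_k/\mathcal L'_{k+1}$ embeds in $A_E\otimes y_EQ_E$.

The image of $I_{w_E}$ lies in $\mathcal L_k$. By (3) and the same two lemmas, it maps onto $A_E\otimes y_EQ_E$. So $\mathcal L$ and $\mathcal L'$ have the same graded pieces. ∎

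## 4. Reduction at the infinite places

Let $H=\prod_C\mathrm{GL}_{|C|}(T_C)$, with complexified Lie algebra $\mathfrak h$ and maximal compact subgroup $K_H$. The signs (1) define a character $\eta$ of $\pi_0(H)$. The blocks of $E$ define an upper triangular parabolic subgroup $P_E$, with Levi subgroup $H_E$.

For an $R_E$-module $Q$, let $\mathcal F_E(Q)$ be the *unnormalized* induced module of $K_H$-finite functions $f:H\to Q$ with
$$f(pg)=\prod_S|\det p_S|^{x_S}f(g)\qquad(p\in P_E).$$
Here $|\cdot|$ is the absolute value of the norm from $T_C$ to $\mathbb R$. Write $\mathcal F=\mathcal F_\emptyset$, so that $\mathcal F_E(Q)\subset\mathcal F(Q)$. A *family* is a subquotient of some $\mathcal F(R)^k$, as an $(\mathfrak h,K_H)$-module over $R$.

**Proposition 6.** *There is an exact, faithful, $R$-linear functor $\Phi$ from families to $(\mathfrak g,K)$-modules over $R$ with the following properties.*

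(a) *Naturally in $Z$,*
$$H^k(\mathfrak g,K;\Phi Z\otimes V)\cong H^{k-q_\sigma}(\mathfrak h,K_H;Z\otimes\eta).$$

(b) *There is an isomorphism $\Phi\mathcal F(R)\cong I_\infty$ whose reduction carries $\Phi\mathcal F_E(R_E)$ onto $A_E$, for every $E$.*

*Proof.* We define $\Phi$ on modules of finite length having the generalized infinitesimal character of the trivial representation. For a family we then put $\Phi Z=\varprojlim\Phi(Z/\mathfrak m^jZ)$ on each $K$-type. Exactness persists by the Artin–Rees lemma. Property (a) persists because the cochain spaces at each stage are finite-dimensional.

*Step 1: separating the chains.* By Lemma 1, $I_\infty\cong I_{o,\infty}$. Passing from $u_E$ to $o$ exchanges whole blocks. So this isomorphism takes $A_E$ to the product of the $\Sigma_{S,\infty}|\cdot|^{x_S}$, listed chain by chain.

The last stage of $\Phi$ will be parabolic induction from $\prod_C\mathrm{GL}_{m_C|C|}(F_\infty)$. Its effect on cohomology is given by Shapiro's lemma and Kostant's theorem [BW, III.3]. Only one Kostant component has the required infinitesimal character. We get a natural isomorphism with the cohomology of the Levi subgroup, with coefficients in that component.

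The shift in degree is $\sum\ell_{ij}$, over pairs in different chains with $i$ before $j$ in $o$. By Lemma 1, this is the contribution of those pairs to $q_\sigma$.

It remains to treat the factors of this Levi subgroup. The constructions below apply equally to products, so we describe one chain, of rank $m$ and length $d$, at one place $v$. Number its members $\sigma_1,\dots,\sigma_d$ and put
$$X(x)=\sigma_{1,v}|\cdot|^{x_1}\times\dots\times\sigma_{d,v}|\cdot|^{x_d}.$$
For small real $x$ this is a standard module with a unique irreducible submodule. At each embedding, the infinitesimal character of $X(0)$ consists of $m$ disjoint strings of $d$ consecutive numbers. Write $H_v$ for the relevant factor of $H$, and $\mathcal F_x$ for its principal series at $x$.

*Step 2: a real place.* Here $H_v=\mathrm{GL}_d(\mathbb C)^{\lfloor m/2\rfloor}\times\mathrm{GL}_d(\mathbb R)^{m\bmod2}$. It is the Levi subgroup of a $\theta$-stable parabolic subalgebra of $\mathfrak{gl}_{md}$, with nilradical $\mathfrak u$. The $m$ strings are disjoint, so we are in the good range for cohomological induction. We use three standard facts about that range.

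* Only one derived functor $\mathcal R$ is nonzero. It is exact and takes irreducible modules to irreducible modules [KV, Thm. 8.2].
* It takes a standard module to the standard module with parameter shifted by $\rho(\mathfrak u)$ [Vo, Thms. 6.6.15 and 8.2.4; KV, Ch. XI]. Thus there is a character $\xi$ of $H_v$ with $\mathcal R(\mathcal F_x\otimes\xi)\cong X(x)$ for all small real $x$. This is the character for which $\mathcal R(\xi)$ is the Speh representation.
* There is a natural Frobenius reciprocity spectral sequence [Vo, Thm. 6.3.4]
$$\operatorname{Ext}^a\big(H_b(\mathfrak u,W),Z\otimes\textstyle\bigwedge^{\rm top}\mathfrak u\big)\Rightarrow\operatorname{Ext}^{a+b-\dim(\mathfrak u\cap\mathfrak k)}(W,\mathcal RZ).$$

We use the functor $Z\mapsto\mathcal R(Z\otimes\xi)$. Take $W$ dual to the coefficient module. By Kostant's theorem and Wigner's lemma, only $b=\dim\mathfrak u$ contributes, exactly as in [VZ, §5]. This gives (a) for this factor, for some character of $\pi_0(H_v)$. The shift is
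$$\dim\mathfrak u-\dim(\mathfrak u\cap\mathfrak k)=d\lfloor m^2/4\rfloor+\tbinom d2\tbinom m2,$$
which is the contribution of this chain and place to $q_\sigma$.

To identify the character when $m$ is odd, take $Z=\mathcal F_0$. The right side of (a) is then nonzero exactly when the character is trivial. By [BW, III.3.3] and [Cl, Lemme 3.14], the left side is nonzero exactly when $-1\in\mathrm O(m)$ acts trivially on each $\sigma_{i,v}$ tensored with its Kostant coefficient module. The highest weight of that module has coordinate sum
$$m\big(a-s_i-\tfrac{n-m}2\big),$$
where $a$ is the total rank preceding $i$ in $o$. For odd $m_j$ and real $\tau$ we have $-s_j\in\Lambda_j^\tau$, so distinct chains of odd rank do not overlap. Hence $a\equiv a_i\pmod 2$, and $a_i-s_i$ is constant along the chain. This gives (1).

For (b) we must pass from individual $x$ to the formal family. Let $B$ be the local ring of $\mathbb C[x]$ at $0$. Form both $\mathcal R(\mathcal F_x\otimes\xi)$ and $X(x)$ over $B$. On each $K$-type, cohomological induction is computed by a finite complex of finite free $\mathbb C[x]$-modules, compatibly with base change. At $x=0$ this complex has cohomology in only one degree. So both families are free over $B$ on each $K$-type, and they specialize correctly near $0$.

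The dual of $X(0)$ is generated by a lowest $K$-type $\beta$, which has multiplicity one [Vo, Ch. 6]. By Nakayama's lemma, the $B$-duals of both families are quotients of
$$\big(U(\mathfrak{gl}_{md})\otimes_{U(\mathfrak k)}\beta\big)\otimes B .$$
By freeness, an element lies in either kernel exactly when its specialization does so for all small real $x$. By multiplicity one, the kernel at $x$ depends only on the isomorphism class of the fibre. So the two kernels agree, and the families are isomorphic.

Now set $x_e=0$ for $e\in E$. The image of $\mathcal F_E$ and the product of Speh representations are both direct summands on each $K$-type. Both are irreducible for general small real $x$, by generic irreducibility of parabolic induction [SV] and the first fact above. They then both equal the unique irreducible submodule of $X(x)$. So the two summands coincide.

*Step 3: a complex place.* Here $H_v=\mathrm{GL}_d(\mathbb C)^m$, and $X(x)$ is a product of $md$ characters forming $m$ strings. The proof of Lemma 1 shows that exchanging characters in different strings is an isomorphism over $R$. Collecting each string gives $X(x)\cong\operatorname{Ind}(\mathcal F_x\otimes\xi)$ over $R$, for a character $\xi$ of $H_v$. We use the parabolic induction functor $Z\mapsto\operatorname{Ind}(Z\otimes\xi)$.

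Up to a twist, $\Sigma_{S,v}$ is the irreducible product of $m$ unitary characters of $\mathrm{GL}_{|S|}(\mathbb C)$, one from each string. So the same exchanges prove (b). Kostant's theorem proves (a), with shift
$$d^2\tbinom m2=d\tbinom m2+2\tbinom d2\tbinom m2 .$$
This is again the required contribution to $q_\sigma$. ∎

## 5. Proof of Theorem A

Put
$$\mathcal N=\{f\in\mathcal F(I_f):\ f|_E\in\mathcal F_E(Q_E)\text{ for all }E\},$$
and filter it as we did $\mathcal L$. At each level it is a family. The functor $\Phi$ is exact and $R$-linear, so it commutes with kernels and with tensoring by finitely generated $R$-modules. Propositions 5 and 6 therefore give $\Phi\mathcal N=\mathcal L$, equivariantly for $G(\mathbb A_f)$. By faithfulness, they also give
$$\mathcal N_k/\mathcal N_{k+1}\cong\mathcal F_E(y_EQ_E)\qquad(E=E_k). \tag{4}$$
In view of Propositions 4 and 6(a), it suffices to construct a quasi-isomorphism
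$$\psi:C^*(\mathfrak h,K_H;\mathcal N\otimes\eta)\longrightarrow\mathcal K_\sigma .$$

**Invariant forms.** Put $K_E=K_H\cap H_E$ and $\theta_S=d\log|\det_S|$. The classical computation of the cohomology of $\mathrm U(d)$ and $\mathrm U(d)/\mathrm{SO}(d)$ [Bo] gives
$$C^*(\mathfrak h_E,K_E;Q_E\otimes\eta)=\textstyle\bigwedge\langle\theta_S\rangle\otimes\Omega_E\otimes Q_E .$$
The pair is symmetric and $\mathfrak h_E$ acts on $Q_E$ by a character. So the differential is multiplication by $\sum_Sx_S\theta_S$.

We change basis. For a chain $C$, let $x_C$ be the variable of its lowest vertex, and let $\theta_C=\sum_{S\subset C}\theta_S$. For $e\notin E$, let $\theta_e$ be the sum of the $\theta_S$ over the blocks above $e$ in its chain. Then
$$\sum_Sx_S\theta_S=\sum_Cx_C\theta_C+\sum_{e\notin E}x_e\theta_e . \tag{5}$$
Restriction from $H_{E+e}$ to $H_E$ preserves each $\theta_C$ and each $\theta_{e'}$ with $e'\notin E+e$. It maps $\Omega_{E+e}$ into $\Omega_E$. In particular, **no restricted form involves $\theta_e$**.

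Let $\vartheta_E=\bigwedge_S\theta_S$, with the blocks listed chain by chain. Up to sign it is the product of all the new basis elements. We have
$$\theta_e\wedge\vartheta_{E+e}=(-1)^{k(E+e,e)}\vartheta_E. \tag{6}$$
Identify the $E$-summand of $\mathcal K_\sigma$ with $\vartheta_E\,\Omega_E\otimes\Pi_E$. This respects degrees.

**The map.** Given a cochain $c$, reduce it to $R_E$, evaluate its values at $1\in H$, and restrict it to $\mathfrak h_E$. This defines a chain map
$$c\mapsto c_E\in C^*(\mathfrak h_E,K_E;Q_E\otimes\eta).$$
For $e\notin E$ we have
$$c_E|_{x_e=0}=\operatorname{res}(c_{E+e}). \tag{7}$$
By (7) and (Q2), every component of $c_E$ involving $\theta_e$ is divisible by $x_e$ in $Q_E$. So the component $c_E^{\rm top}$ involving all the $\theta$'s is divisible by $y_E$. Define
$$\psi(c)_E=y_E^{-1}c_E^{\rm top}\bmod\mathfrak m\ \in\ \vartheta_E\,\Omega_E\otimes\Pi_E .$$

**Compatibility with the differential.** Let $c_E^{(C)}$ and $c_E^{(e)}$ be the components of $c_E$ lacking exactly $\theta_C$ and exactly $\theta_e$. By (5),
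$$(dc)_E^{\rm top}=\sum_Cx_C\theta_C\wedge c_E^{(C)}+\sum_{e\notin E}x_e\theta_e\wedge c_E^{(e)} .$$
Each $c_E^{(C)}$ is divisible by $y_E$. So the first sum contributes nothing to $\psi(dc)_E$.

Each $c_E^{(e)}$ is divisible by $y_{E+e}=y_E/x_e$. By (7), the quotient reduces modulo $x_e$ to the restriction of $y_{E+e}^{-1}c_{E+e}^{\rm top}$. Hence
$$\psi(dc)_E=\sum_{e\notin E}\theta_e\wedge(\operatorname{res}\otimes\iota_e)\,\psi(c)_{E+e},$$
where $\iota_e:\Pi_{E+e}\to\Pi_E$ is the map in (Q3). By (Q3) and (6), this says that $\psi d=d\psi$.

**Quasi-isomorphism.** The map $\psi$ takes cochains with values in $\mathcal N_k$ to the summands indexed by $E_j$ with $j\ge k$. By (4) and Shapiro's lemma, its graded piece at $E=E_k$ is the composite of two surjections:
$$C^*(\mathfrak p_E,K_E;y_EQ_E\otimes\eta)\longrightarrow C^*(\mathfrak h_E,K_E;y_EQ_E\otimes\eta)\longrightarrow\vartheta_E\,\Omega_E\otimes\Pi_E .$$

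Choose an element of the centre of $\mathfrak h_E$ that is positive on the roots in the nilradical of $\mathfrak p_E$. It acts invertibly on the kernel of the first map, since its eigenvalues modulo $\mathfrak m$ are nonzero. By Cartan's formula, this action is also null-homotopic. So the kernel is acyclic.

The middle complex is the Koszul complex of the regular sequence $(x_S)$ on a free $R_E$-module. The second map is its augmentation, so it too is a quasi-isomorphism.

Thus $\psi$ is surjective, which shows that $d^2=0$ on $\mathcal K_\sigma$. It is a quasi-isomorphism on the graded pieces of a finite filtration, and hence a quasi-isomorphism. All the maps are $G(\mathbb A_f)$-equivariant. This proves Theorem A. ∎

## 6. Proof of Theorem B, and examples

Take $G(\widehat{\mathbb Z})$-invariants in Theorem A. Only unramified supports survive, and the normalized operators preserve the normalized spherical vector. This proves the first assertion.

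If no edge is obstructed, the resulting complex is a tensor product over the chains. For a chain $C$, the duals of the restriction maps make
$$\mathsf A=\mathbb C\oplus\bigoplus_{d\ge1}\Omega_C(d)^*\,t^d$$
an associative algebra with Hilbert series $\mathsf A_m^\pm$. The complex of $C$ is dual to the $t^{|C|}$-part of the reduced bar complex of $\mathsf A$. So we must compute $\operatorname{Tor}^{\mathsf A}(\mathbb C,\mathbb C)$.

The trace forms are primitive and the Pfaffian is multiplicative. Therefore $\mathsf A$ is a Rees algebra
$$\mathsf A=\bigoplus_{j\ge0}z^j\textstyle\bigwedge U_j,\qquad z=z_\pm,$$
for an increasing sequence of graded spaces $0=U_0\subset U_1\subset\cdots$. The element $z$ is central and is not a zero divisor. The augmentation ideal $\mathfrak a$ satisfies $\mathfrak a^2=z\mathfrak a$, because $\max(i,j)\le i+j-1$ for $i,j\ge1$.

It follows that $\bar{\mathsf A}=\mathsf A/z\mathsf A$ has a square-zero augmentation ideal, with series $\beta=(1-z)\mathsf A_m^\pm-1$. It also follows that $\mathfrak a/z\mathfrak a$ is a trivial module, with series $z+\beta$. The standard change of rings gives
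$$\operatorname{Tor}^{\mathsf A}_{j+1}(\mathbb C,\mathbb C)=\operatorname{Tor}_j^{\mathsf A}(\mathfrak a,\mathbb C)=\operatorname{Tor}_j^{\bar{\mathsf A}}(\mathfrak a/z\mathfrak a,\mathbb C).$$
The last space has series $(z+\beta)\beta^j$. So the total series is
$$1+\frac{q(z+\beta)}{1-q\beta}=\frac{1+qz}{1-q\beta}=\mathsf P_m^\pm .\qquad∎$$

**The groups $\mathrm{SL}_n(\mathbb Z)$.** The group $H^{\binom{n+1}2-k}(\mathrm{SL}_n(\mathbb Z);\mathbb C)$ is dual to
$$H_c^k(Y_n,\mathbb C)\oplus H_c^k(Y_n,\det). \tag{8}$$
For both coefficient systems, $\Lambda$ consists of $n$ consecutive numbers. Put $w_i=\max\Lambda_i-\min\Lambda_i$. The classification of Chenevier and Lannes [CL, Thm. F] gives
$$m_i=2\Rightarrow w_i=11\text{ or }w_i\ge15\text{ is odd},\qquad m_i\in\{3,4\}\Rightarrow w_i\ge19,\qquad m_i\ge5\Rightarrow w_i\ge23. \tag{9}$$

For $n\le17$, the only possible $\pi_i$ are thus the trivial character and the modular forms $\Delta$ and $E_4\Delta$. The exponents of any two rank-two vertices differ by an integer. So only the standard central values of these two forms can obstruct an edge. Both values are nonzero, because the forms are positive on the imaginary axis. Hence Theorem B gives all Betti numbers of $\mathrm{SL}_n(\mathbb Z)$ for $n\le17$ in closed form.

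For example, let $B_n(q)$ be the Poincaré polynomial of (8), and put $p_d^\pm=[t^d]\mathsf P_1^\pm$. Then $B_n=p_n^++p_n^-$ for $n\le11$, and
$$B_{12}=p_{12}^++p_{12}^-+q^{12}(p_{10}^++p_{10}^-),\qquad 
B_{13}=p_{13}^++2q^{13}p_{10}^-+q^{25}p_9^+ .$$

These formulas admit two independent checks. For $n=6$ they give classes in degrees $0,5,5,8,9,10$, as in [EGS]. At $q=-1$ the series (2) become $1/(1+t+t^2)$ and $1/(1+t^2)$. So $B_{12}(-1)=B_{13}(-1)=0$, in agreement with the vanishing of the Euler characteristic for $n>10$ [Ho1].

## 7. Proof of Theorem C

Call a vertex *small* if $m_i=1$, and *large* otherwise. The bounds (9) were applied to the cohomology of $\mathrm{SL}_n(\mathbb Z)$ in [GG, De]. Combined with Theorem A, they give the following estimate.

**Proposition 7.** *A support with a large vertex contributes to (8) only in degrees $k\ge2n+5$.*

*Proof.* For a large vertex $i$, put $z_i=1$ if $L(\frac12,\pi_i)=0$ and $s_i$ is the midpoint of an edge between small vertices. Call that edge *frozen*. Otherwise put $z_i=0$. If $z_i=1$, then $m_i$ is even. An edge between small vertices that is not frozen is never obstructed.

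*Small chains.* Filter the complex by the number of edges of $E$ that are frozen or join large vertices. Each graded piece is a direct sum of tensor products. One factor comes from the large vertices; it has zero differential and lies in degrees $\ge1$. The other factors are the unobstructed complexes of the small chains, with the membership in $E$ of the frozen edges prescribed.

We claim that a small chain of length $d$ with $f$ prescribed edges has cohomology in degrees $\ge2d-1-2f$. For $f=0$ this follows from (2). In general we induct on $f$.

* If a prescribed edge is absent, the complex is a tensor product for two shorter chains. Its cohomology lies in degrees $\ge2d-2f$.
* If a prescribed edge is present, the complex is the quotient of the complex in which that edge is free by the subcomplex in which it is absent. The long exact sequence gives the claim.

Small chains are the maximal runs of small points in $\Lambda$. All but at most one of them lie immediately below a point of some large $\Lambda_i$. Let $t_i\le m_i-1$ count those lying immediately below a point of $\Lambda_i$ other than its minimum. There are then at most $1+\sum(1+t_i)$ small chains. So cohomology in degree $k$ requires
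$$k-2n\ \ge\ \sum_{i<j}\ell_{ij}+\sum_{i\text{ large}}\big(\lfloor m_i^2/4\rfloor-2m_i-1-t_i-2z_i\big). \tag{10}$$

*Counting inversions.* Let $u_{ij}$ be the number of points of $\Lambda_j$ strictly between $\min\Lambda_i$ and $\max\Lambda_i$. Then $\sum_{j\ne i}u_{ij}=w_i+1-m_i$. Counting pairs of the forms $(\min\Lambda_i,b)$ and $(a,\max\Lambda_j)$ gives
$$\ell_{ij}\ge\begin{cases}u_{ij}+u_{ji}-1&\text{if }u_{ij}u_{ji}\ne0,\\ u_{ij}+u_{ji}&\text{otherwise.}\end{cases}$$
If $z_i=1$ and $m_i\ge4$, each of the two small points next to the centre of $\Lambda_i$ contributes $m_i/2\ge2$, where this estimate counts only $1$. The surplus cancels the term $-2z_i$ in (10).

Let $N\ge1$ be the number of large vertices. For each of them put
$$v_i=w_i+1-m_i-t_i\ \ge\ \max(0,\,w_i+2-2m_i).$$
At least $t_i$ of the points counted by $\sum_ju_{ij}$ are small. So the number $k_i$ of large $j\ne i$ with $u_{ij}\ne0$ is at most $\min(N-1,v_i)$.

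Put $\alpha_i=\lfloor m_i^2/4\rfloor-2m_i-1$, lowered by $2$ when $m_i=2$ and $z_i=1$. Then (10) gives
$$k-2n\ \ge\ \sum_{i\text{ large}}\big(\alpha_i+v_i-k_i/2\big).$$
By (9) and $L(\frac12,\Delta)\ne0$, we have the following bounds.

| $m_i$ | 2, $z_i=0$ | 2, $z_i=1$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | $\ge11$ |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $\alpha_i$ | $-4$ | $-6$ | $-5$ | $-5$ | $-5$ | $-4$ | $-3$ | $-1$ | $1$ | $4$ | $\ge7$ |
| $v_i\ge$ | 9 | 13 | 15 | 13 | 15 | 13 | 11 | 9 | 7 | 5 | 0 |

In every case $\alpha_i+v_i\ge5$ and $\alpha_i+v_i/2\ge\frac12$. Therefore
$$k-2n\ \ge\ N\max\big(\tfrac{11-N}2,\tfrac12\big)\ \ge\ 5.\qquad∎$$

For each of the two coefficient systems in (8), there is one support without large vertices. It is a single chain with $q_\sigma=0$. Together these two supports contribute $[t^n](\mathsf P_1^++\mathsf P_1^-)$. Since $\binom{n+1}2-(2n+4)=\binom{n-1}2-5$, this proves the first assertion of part 1.

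Give the monomial $t^nq^k$ the *excess* $k-2n$. By (2), the terms of $\mathsf P_1^++\mathsf P_1^-$ of negative excess are
$$q^3t^2+qt\sum_gc_g\,q^{2g}t^g .$$
This completes part 1.

For part 2, put $\mathsf W=\sum\dim W_0H_c^k(\mathcal A_g)\,t^gq^k$. By [BCGP, §1.3],
$$(1+qt)\,\mathsf W=\sum_{n,k}\dim H_c^k(Y_n,\mathbb C)\,t^nq^k .$$
So Theorem B determines $\mathsf W$ in terms of level one cusp forms and their central values. The coefficients of $\mathsf W$ are nonnegative, so the excess of its terms is bounded below.

Let $\mathsf W'=\mathsf W-\mathsf P_1^+/(1+qt)$. By Proposition 7, every term of $(1+qt)\mathsf W'$ has excess at least $5$. Multiplication by $qt$ lowers excess by exactly one, so every term of $\mathsf W'$ has excess at least $6$. By (2), the terms of $\mathsf P_1^+/(1+qt)$ of excess less than $5$ are exactly $\sum_gc_g\,q^{2g}t^g$. This proves part 2. ∎

## References

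[AGM] A. Ash, P. Gunnells, M. McConnell, *Cohomology of congruence subgroups of $SL_4(\mathbb Z)$*, J. Number Theory 94 (2002).

[AMP] A. Ash, J. Miller, P. Patzt, *Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n(\mathbb Z)$ and $GL_n(\mathbb Z)$*, arXiv:2404.13776.

[BCGP] F. Brown, M. Chan, S. Galatius, S. Payne, *Hopf algebras in the cohomology of $\mathcal A_g$, $GL_n(\mathbb Z)$, and $SL_n(\mathbb Z)$*, arXiv:2405.11528.

[BHHM] J. Bajpai, G. Harder, I. Horozov, M. Moya Giusti, *Boundary and Eisenstein cohomology of $SL_3(\mathbb Z)$*, Math. Ann. 377 (2020).

[Bo] A. Borel, *Sur la cohomologie des espaces fibrés principaux et des espaces homogènes de groupes de Lie compacts*, Ann. of Math. 57 (1953).

[BPP] F. Brown, E. Panzer, J.-L. Portner, *The motivic Lie algebra embeds into the cohomology of the general linear group*, arXiv:2607.29671.

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

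[CL] G. Chenevier, J. Lannes, *Automorphic Forms and Even Unimodular Lattices*, Springer, 2019.

[Cl] L. Clozel, *Motifs et formes automorphes*, in Automorphic Forms, Shimura Varieties, and L-functions I, Academic Press, 1990.

[CS] W. Casselman, F. Shahidi, *On irreducibility of standard modules for generic representations*, Ann. Sci. ÉNS 31 (1998).

[De] T. Deng, *Vanishing near the virtual cohomological dimension of $SL_n(\mathbb Z)$*, arXiv:2610.39960.

[EGS] P. Elbaz-Vincent, H. Gangl, C. Soulé, *Perfect forms, K-theory and the cohomology of modular groups*, Adv. Math. 245 (2013).

[Fr1] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ÉNS 31 (1998).

[Fr2] J. Franke, *A topological model for some summand of the Eisenstein cohomology of congruence subgroups*, in Eisenstein Series and Applications, Birkhäuser, 2008.

[FS] J. Franke, J. Schwermer, *A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups*, Math. Ann. 311 (1998).

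[GG] N. Grbac, H. Grobner, *On the cohomology of $SL_n(\mathbb Z)$ beyond the "stable range"*, 2025.

[Ha] G. Harder, *Eisenstein cohomology of arithmetic groups. The case $GL_2$*, Invent. Math. 89 (1987).

[Ho1] I. Horozov, *Euler characteristics of arithmetic groups*, Math. Res. Lett. 12 (2005).

[Ho2] I. Horozov, *Computations of cohomology of arithmetic groups, Part 1*, arXiv:2609.28869.

[HR] G. Harder, A. Raghuram, *Eisenstein Cohomology for $GL_N$ and the Special Values of Rankin–Selberg L-Functions*, Ann. of Math. Studies 203, 2020.

[KV] A. Knapp, D. Vogan, *Cohomological Induction and Unitary Representations*, Princeton, 1995.

[LS] R. Lee, J. Schwermer, *Cohomology of arithmetic subgroups of $SL_3$ at infinity*, J. reine angew. Math. 330 (1982).

[MW1] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. ÉNS 22 (1989).

[MW2] C. Mœglin, J.-L. Waldspurger, *Spectral Decomposition and Eisenstein Series*, Cambridge, 1995.

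[PW] P. Patzt, T. Willwacher, *The graph complex and the homology of the general linear groups revisited*, arXiv:2610.12263.

[Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).

[SV] B. Speh, D. Vogan, *Reducibility of generalized principal series representations*, Acta Math. 145 (1980).

[Vo] D. Vogan, *Representations of Real Reductive Lie Groups*, Birkhäuser, 1981.

[VZ] D. Vogan, G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).

[We] U. Weselmann, *Siegel modular varieties and the Eisenstein cohomology of $PGL_{2g+1}$*, arXiv preprint, 2013.
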